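# Rank-Pair Conflict Detectors: Making Consensus on Arbitrary Values Take Θ(log log n) Steps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $n$ asynchronous processes can reach consensus on values from an arbitrary domain, using only read/write registers, in $O(\log\log n)$ expected steps per process against an oblivious adversary. The best previous bound was $O(\log n/\log\log n)$, and a doubly logarithmic bound was known only for small domains. Agreement holds in every execution. The improvement comes from a new *rank-pair conflict detector*, which replaces $\Theta(\log n)$-bit identifiers by $O(\log\log n)$-bit pairs, much as zip-zip trees replace the priorities of a treap. A just-in-time variant needs no bound on the number, $k$, of participants, and finishes in $O(\log\log k+\log(1/\delta))$ steps per process with probability $1-\delta$. We also prove a matching lower bound, which holds even if the processes share a perfect coin. Consequently, consensus on arbitrary values has expected step complexity $\Theta(\log\log n)$, and $m$-valued adopt-commit has expected step complexity $\Theta(\log\log\min\{m,n\})$.

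## 1 Introduction

In the ***consensus*** problem, each of $n$ processes has an input, and all must decide on the same one of these inputs, however the processes are delayed or stopped. No deterministic protocol can do this with read/write registers [17]. Randomized protocols can, and they are especially fast against an ***oblivious adversary***, which fixes the order of steps without seeing the coin flips. The fastest ones alternate between two objects [3]:

1. a ***conciliator***, which produces agreement with good probability; and
2. an ***adopt-commit object*** [11], which lets processes recognize agreement and decide safely.

In 2012, Aspnes [4] gave a conciliator that takes $O(\log\log n)$ steps per process. Aspnes and Ellen [6] gave an adopt-commit object for $m$ possible values that takes $O(\log m/\log\log m)$ steps. Together these solve consensus in $O(\log\log n)$ expected steps, but only for up to $(\log n)^{O(\log\log\log n)}$ values.

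For general inputs one can agree on a process identifier, so that $m=n$. This is also the case needed by the universal construction of Herlihy [14]. The resulting bound is $O(\log n/\log\log n)$, and to our knowledge it has not been improved. Thus, recognizing agreement has cost exponentially more than producing it.

There are reasons to suspect that this cost is inherent. Aspnes and Ellen [6] showed that anonymous processes need $\Omega(\min\{\log m/\log\log m,\,n\})$ steps for adopt-commit or consensus, even with randomization. For processes with identifiers, they proved a worst-case lower bound of $\Omega(\min\{\log m/\log\log m,\ \sqrt{\log n}/\log\log n\})$ for adopt-commit. This leaves open the expected cost of general consensus in the standard model, where processes have both identifiers and coins.

In this paper, we determine this cost. Our results are as follows.

- Consensus on arbitrary values can be solved in $O(\log\log n)$ expected steps per process (Theorem 2).
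- If only $k$ processes participate, then $O(\log\log k+\log(1/\delta))$ steps suffice with probability $1-\delta$. The protocol knows neither $k$ nor $\delta$ (Theorem 3).
- Adopt-commit on $m$ values can be solved in $O(\log\log\min\{m,n\})$ expected steps (Corollary 1).
- Both problems require $\Omega(\log\log\min\{m,n\})$ expected steps, even with a shared coin (Theorem 4).

Our detector has a parallel in the ***zip-zip tree*** of Gila, Goodrich, and Tarjan [13]. They replace the long priorities of a treap by pairs. The first coordinate divides the keys into small groups, and the second is drawn uniformly from a range of polylogarithmic size. This is enough because ties matter only within a group.

We likewise give a process a pair, consisting of its current stage and a uniform number from a polylogarithmic range. A process whose pair is not tied can use it as a short name, and short names make conflicts cheap to detect. The difficulty here is that the adversary chooses the sizes of the groups, so it can force ties. However, a tie is good evidence that the group is large. We therefore have each process do a small piece of a shared computation before drawing its pair. By the time of the first tie in a stage, the group has very likely finished a whole level of a computation of depth $O(\log\log n)$. The output of this computation supplies a short name to everyone who is left.

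***Additional Prior Work.*** Chandra [10] and Aumann [8] gave earlier polylogarithmic protocols against weak adversaries; see Aspnes [5] for the history. Attiya and Censor-Hillel [7] showed that the probability of not terminating can decay at most exponentially. Giakkoupis and Woelfel [12] proved such a bound for two processes, so the $\log(1/\delta)$ term in Theorem 3 is necessary.

In the related test-and-set problem, the losers need not learn who won. Alistarh and Aspnes [1] solved it in $O(\log\log n)$ expected steps, and Giakkoupis and Woelfel [12] in $O(\log^* k)$. Alistarh and Ellen [2] recently studied its solo step complexity. These algorithms do not give consensus, since the winner may stop before announcing its value.

We use several known tools. The splitter is due to Lamport [16] and Moir and Anderson [20], and Luchangco, Moir, and Shavit [18] used it as a fast path for uncontended consensus. Trees that record shared progress come from the write-all algorithms of Kanellakis and Shvartsman [15] and Martel, Park, and Subramonian [19]. Our lower bound uses delayed writes, as in the covering arguments of Burns and Lynch [9], and its final counting step is that of Aspnes and Ellen [6].

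## 2 A Review of Shared-Memory Consensus

This section fixes the model and recalls three known constructions, with short proofs. Logarithms are base two.

***The Model.*** Processes have distinct identifiers and private coins. They communicate through atomic multi-writer registers, which in our algorithms are initially empty. A ***step*** is one read or one write.

The adversary chooses the inputs and a ***schedule***, which is a sequence of identifiers, before any coin is flipped. At each position, the named process takes its next step, unless it has already returned. Safety conditions must hold for all schedules and all coin outcomes. Our upper bounds are on the expectation of the maximum number of steps taken by any process. Our lower bound holds even for the maximum, over processes, of the expected number of steps.

Our protocols consist of phases that use disjoint registers and fresh coins, and that all processes visit in the same order. Fixing the coins of earlier phases fixes the participants in the next phase, their inputs, and the times at which they are offered steps. Hence, a probability bound for one phase remains valid conditioned on all earlier phases.

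***Splitters.*** A ***splitter*** has two registers, $X$ and $D$. A process writes its identifier to $X$ and reads $D$. If $D$ is nonempty, it loses. Otherwise it writes 1 to $D$, reads $X$, and wins if and only if it finds its own identifier. This takes at most four steps.

A process can lose only if another process has accessed the same splitter. Also, at most one process wins. Indeed, suppose $p$ and $q$ both win and $p$ writes $X$ first. Then $p$ reads $X$ before $q$ writes it, so $q$ finds $D$ nonempty, a contradiction.

***Conflict Detectors and Adopt-Commit.*** In a ***detector***, each process supplies an input and then accepts or rejects. A detector is ***safe*** if two processes with different inputs never both accept. It is ***complete*** if nobody rejects when all inputs are equal. A safe and complete detector is a ***conflict detector*** [6].

In an adopt-commit object, each process supplies a value and then either commits or adopts a value. There are three requirements:

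- *Validity:* every output value is an input value.
- *Coherence:* if some process commits $v$, then every output value is $v$.
- *Convergence:* if all inputs are equal, then every process that finishes commits.

**Lemma 1** (cf. [6])**.** *Suppose each process holds a value and has accepted or rejected, and all accepting processes hold the same value. Two more steps give outputs that satisfy validity and coherence. If nobody rejects, then every process that finishes commits.*

*Proof.* Use two registers, $V$ and $C$. An accepting process writes its value to $V$ and reads $C$. It commits its value if $C$ is empty, and adopts it otherwise. A rejecting process writes 1 to $C$ and reads $V$. It adopts the value found there, or its own value if $V$ is empty.

Only coherence needs an argument. If $p$ commits $v$, then all accepting processes hold $v$. Every rejecting process writes $C$ after $p$ reads it, and hence finds $v$ in $V$. ∎

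In particular, a conflict detector gives an adopt-commit object.

***Aspnes's Conciliator.*** From now on, $h\ge3$ is an integer and $L=2^h$.

**Lemma 2** (Aspnes [4])**.** *There is a protocol in which any number of processes take $6h$ steps each, and each returns the input of some process. If at most $2^L$ processes participate, then all outputs are equal with probability at least $1-1/L$.*

*Proof.* Let $p_i=2^{-2^{h-i}}$ for $1\le i\le h$, and let $p_i=1/2$ for $h<i\le 6h$. Each process creates a *persona*, consisting of its identifier, its input, and independent bits $c_1,\dots,c_{6h}$ with $\Pr(c_i=1)=p_i$. In step $i$, a process whose current persona has $c_i=1$ writes that persona to register $R_i$. Any other process reads $R_i$ and switches to the persona found there, if there is one. Finally, each process returns the input in its persona.

Let $Z_i$ be the number of distinct personae held on completing step $i$, minus one, or zero if there are none. Condition on all bits of index less than $i$. This fixes the personae used in step $i$, which we order by first use. The $a$-th persona survives only if its bit is 1 or the first $a$ bits are all 0. This has probability $p_i+(1-p_i)^a$. Summing over $a\ge2$ gives
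$$E[Z_i]\le p_iE[Z_{i-1}]+1/p_i,$$
and also $E[Z_i]\le\frac34E[Z_{i-1}]$ when $p_i=1/2$.

By induction, $E[Z_i]\le(i+1)2^{2^{h-i}}$ for $0\le i\le h$. Thus $E[Z_h]\le2(h+1)\le 2^h$, and $E[Z_{6h}]\le2^h(3/4)^{5h}\le2^{-h}$. The claim follows from Markov's inequality. ∎

## 3 Rank-Pair Conflict Detectors

We now build a detector for $L$-bit inputs that takes $O(\log L)$ steps, for any number of processes.

***Two Slow Detectors.*** We begin with two standard constructions, each too slow on its own.

The first checks an input one bit at a time, using registers $A[i,b]$ for $1\le i\le L$ and $b\in\{0,1\}$. To ***test*** position $i$, a process with input $x$ writes 1 to $A[i,x_i]$ and then reads $A[i,1-x_i]$. If the latter is empty, the test passes, and we say that the bit $x_i$ is ***certified*** at position $i$.

**Lemma 3.** *At most one bit is ever certified at each position. If all inputs are equal, every test passes.*

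*Proof.* Of two tests of opposite bits at one position, the test that writes later reads a nonempty register. If all inputs equal $x$, nobody writes $A[i,1-x_i]$. ∎

The second construction is a ***tournament***. Each process has a ***name***, which is a leaf of a complete binary tree of height $d$. Each non-root node $y$ has a register $U[y]$. A process climbs from its leaf. At each non-root node $y$, it writes its input to $U[y]$ and reads the register of the sibling of $y$. It rejects if it finds a different input there, and it accepts if it reaches the root.

**Lemma 4.** *If processes with the same name always have the same input, then the tournament is safe and complete. It takes at most $2d$ steps.*

*Proof.* We show by induction on height that all processes reaching a node have the same input. For a leaf, this is the hypothesis. For two processes arriving from the same child, it holds by induction.

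Now consider two processes arriving from different children. The one that wrote its child's register later finds the sibling register nonempty. By induction, that register contains the other process's input. Since the later process did not reject, the inputs are equal. Safety follows at the root, and completeness is immediate. ∎

Testing all positions takes $2L$ steps, and a tournament on identifiers takes $\Theta(\log n)$ steps. But many processes can share the tests, while a few processes can easily choose short names.

***Rank-Pair Detectors.*** A ***rank-pair detector*** uses the registers $A[i,b]$ and three further structures:

- A ***progress tree***, which is a complete binary tree of height $h$ whose leaves are the positions $1,\dots,L$. Each node $z$ has a register $P[z]$. When nonempty, it holds one symbol from $\{0,1,*\}$ for each leaf below $z$.
- A splitter for each ***rank pair*** $(j,r)$, where $0\le j\le h$ and $1\le r\le L^6$.
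- A tournament whose names are the rank pairs and one extra name, 0. Since $(h+1)L^6+1\le L^7$, height $7h$ suffices.

A process with input $x$ goes through stages $j=0,1,\dots,h$. Stage $j$ has two parts.

1. *Work.* Choose a uniformly random node $z$ of height $j$ in the progress tree.
   - If $j=0$, test position $z$. Write $x_z$ to $P[z]$ if the test passes, and write $*$ otherwise.
   - If $j>0$, read the registers of both children of $z$. If both are nonempty, write their concatenation to $P[z]$. Otherwise, perform a dummy read.
2. *Draw.* Choose $r$ uniformly from $\{1,\dots,L^6\}$ and run the splitter for $(j,r)$. A winner leaves the stages and enters the tournament with name $(j,r)$. A loser continues.

The work always takes exactly three steps. A process that loses in every stage reads the root of the progress tree. If it finds $x$, it enters the tournament with name 0. If it finds any other string, it rejects. A process that enters the tournament returns the tournament's verdict.

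There are two ways to treat an empty root. In the ***hasty*** detector, the process rejects. In the ***patient*** detector, it tests all $L$ positions itself, enters the tournament with name 0 if they all pass, and rejects otherwise. Appendix A gives pseudo-code.

**Lemma 5.** *Both detectors are safe. If all inputs are equal, a process can reject only by finding the root empty in the hasty detector.*

*Proof.* Each rank pair is the name of at most one process, the winner of its splitter.

By induction on height, every 0 or 1 written in the progress tree has been certified at its position. Thus, every input bit of a process with name 0 is certified, whether that process read the root or ran the tests itself. By Lemma 3, all processes with name 0 have the same input. Lemma 4 now gives safety.

If all inputs equal $x$, then all tests pass, a nonempty root contains $x$, and nobody rejects in the tournament. ∎

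***Step Analysis.*** The following theorem is the basis of all our upper bounds.

**Theorem 1.** *For any number of processes, any inputs, and any oblivious schedule:*

1. *The hasty detector is safe and takes at most $21h+8$ steps per process. If all inputs are equal, then with probability at least $1-1/L$ nobody rejects.*
2. *The patient detector is safe and complete, and the expected maximum number of steps is at most $21h+10$.*

The proof rests on the next lemma. Its bound covers all processes at once, however many there are.

**Lemma 6.** *With probability at least $1-1/L$, no process that loses in every stage finds the root empty.*

*Proof.* Fix a stage $j$, and condition on the random choices of the earlier stages. A process's progress through the stages depends only on its splitter operations, and different stages use different splitters. Moreover, the work takes exactly three steps. So the conditioning determines which processes take a first splitter step in stage $j$, and when they take it.

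Order these processes by that time. Call the first $L^2$ of them ***early***, or all of them if there are fewer. The stage-$j$ choices of the early processes are still independent and uniform. Call stage $j$ ***good*** if

- (a) the early processes draw distinct values of $r$; and
- (b) if there are $L^2$ early processes, then every node of height $j$ is chosen by one of them.

Condition (a) fails with probability at most $\binom{L^2}{2}/L^6\le1/(2L^2)$. There are at most $L$ nodes of height $j$, so (b) fails with probability at most
$$L(1-1/L)^{L^2}\le Le^{-L}\le 1/(2L^2),$$
using $L\ge8$. Hence all stages are good with probability at least $1-(h+1)/L^2\ge1-1/L$.

Assume that all stages are good. We claim that whenever a process loses in stage $j$, all progress registers of height $j$ are already nonempty.

At the time of the loss, two processes have accessed the same stage-$j$ splitter. By (a), one of them is not early. So there are $L^2$ early processes, and all have taken their first splitter step. In particular, all have finished their stage-$j$ work, and by (b) they chose every node of height $j$.

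If $j=0$, each of them wrote its chosen node. If $j>0$, each of them lost in stage $j-1$ before beginning this work. By induction, it found both children nonempty, and so it wrote its chosen node. Registers are never emptied, which proves the claim. The case $j=h$ is the lemma. ∎

*Proof (of Theorem 1).* The stages take at most $7(h+1)$ steps, reading the root takes one, and the tournament takes at most $14h$. The total is $21h+8$. The patient detector takes at most $2L$ further steps per process, and by Lemma 6 this happens to some process with probability at most $1/L$. The other claims follow from Lemmas 5 and 6. ∎

## 4 Consensus on Arbitrary Values

The detector compares $L$-bit strings, whereas the inputs to consensus may be much longer. We therefore attach labels to values and compare only the labels.

***Rounds.*** A process enters a ***round*** with a ***token*** $(x,v)$, where $v$ is a value and $x\in\{0,1\}^L\cup\{\bot\}$ is a label. We require that tokens with the same label $x\ne\bot$ have the same value. The process then does the following.

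1. It runs the conciliator of Lemma 2 on its token, obtaining $(x',v')$.
2. It rejects if $x'=\bot$, and otherwise runs the hasty detector on $x'$.
3. It applies Lemma 1 to its verdict and the value $v'$.

**Lemma 7.** *A round takes at most $27h+10$ steps per process and satisfies validity and coherence. If at most $2^L$ processes enter, none with label $\bot$, then with probability at least $1-2/L$ every process that finishes commits.*

*Proof.* The number of steps is at most $6h+(21h+8)+2$. Accepting processes have the same label, hence the same value, so Lemma 1 applies. Under the additional hypotheses, all processes leave the conciliator with the same token, except with probability $1/L$. Given this, nobody rejects, except with probability $1/L$. ∎

To solve consensus, we run a sequence of rounds on fresh registers. A process that commits a value decides it and stops. A process that adopts a value carries it into the next round.

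Every decision is an input, by validity. Consider the lowest-numbered round in which some process commits, say $v$. By coherence, every output of that round has value $v$. Hence no other value enters a later round, and all decisions equal $v$.

**Theorem 2.** *Processes with identifiers $1,\dots,n$ can solve consensus on arbitrary values so that, against an oblivious adversary, the expected maximum number of steps is $O(\log\log n)$.*

*Proof.* Let $h=\max\{3,\lceil\log\log n\rceil\}$, so that $n\le2^L$. In each round, a process labels its current value with an $L$-bit encoding of its own identifier. By Lemma 7, each round is the last with probability at least $3/4$, conditioned on the earlier rounds. The expected maximum is therefore at most $\frac43(27h+10)$. ∎

Each round uses $O(\log^7 n)$ registers, and each register holds at most one input value and $O(\log n)$ other bits.

**Corollary 1.** *There is an $m$-valued adopt-commit object for $n$ processes whose expected maximum number of steps is $O(\log\log\min\{m,n\})$. Validity, coherence, and convergence hold in every execution.*

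*Proof.* By Lemma 1, it suffices to give a conflict detector. If $m\le n$, use the patient detector with $h=\max\{3,\lceil\log\log m\rceil\}$. Otherwise, run the protocol of Theorem 2, and let a process accept if and only if it decides its own input. ∎

***Just-in-Time Labels.*** When few processes participate, identifiers are longer than necessary. In the spirit of the just-in-time ranks of [13], we can start with short random labels and move to longer ones as needed. This variant uses an unbounded supply of registers, and its identifiers need only be distinct.

**Theorem 3.** *There is a consensus protocol for arbitrary values with the following property. For every $k\ge4$, every oblivious schedule containing at most $k$ processes, and every $0<\delta\le1/2$, with probability at least $1-\delta$ no process takes more than*
$$O(\log\log k+\log(1/\delta))$$
*steps. In particular, the expected maximum is $O(\log\log k)$.*

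*Proof.* Run rounds with $h=4,8,16,\dots$. Before each round, a process picks $x\in\{0,1\}^L$ uniformly and runs a splitter belonging to that round and that string. It uses the label $x$ if it wins, and $\bot$ otherwise. Each label other than $\bot$ belongs to at most one process, so the protocol is always safe.

Let $h$ be the first parameter in the sequence with $k\le2^{L/4}$ and $3/L\le\delta$. Then $h=O(\log\log k+\log(1/\delta))$. In this round, two processes pick the same string with probability at most $k^22^{-L}\le2^{-L/2}\le1/L$. If no two do, then no label is $\bot$.

By Lemma 7, no process goes past this round, except with probability $3/L\le\delta$. Since the parameters double, the rounds up to this one take $O(h)$ steps in total. Integrating the tail bound gives the expectation. ∎

## 5 A Matching Lower Bound

We next show that these bounds are optimal. The argument allows all processes to read a common infinite random string for free.

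**Theorem 4.** *For every $m$-valued consensus protocol or adopt-commit object for $n$ processes, there are inputs, an oblivious schedule, and a process whose expected number of steps is $\Omega(\log\log\min\{m,n\})$. This holds for any number and size of registers, and even with a shared coin.*

Say that a process *accepts* if it decides, or commits, its own input. For either problem, this gives a safe and complete detector. Suppose every process takes at most $t$ expected steps, for all inputs and schedules. Set
$$T=\max\{1,\lceil4t\rceil\},\qquad w=2^{T+1},\qquad \mu=4\cdot w!,$$
$$F=(24\mu^2wT)^2,\qquad g=2F^{2T^2}.$$

We assume that $\min\{m,n\}\ge\mu g$ and derive a contradiction. Form $\mu$ disjoint groups of $g$ processes, and give each group its own input value. We first run each group alone. We then interleave parts of two runs so that both still accept.

***A Geometric Schedule.*** The schedule of a group has $2T$ ***epochs***. A process is ***eligible*** in epoch $s$ unless it moved in epoch $s-1$. Each eligible process moves in epoch $s$ independently with probability
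$$q_s=F^{\,s-2T-1}.$$
The processes that move are scheduled once each, in order of identifier. Note that $\sum_sq_s\le2/F\le1/2$. The schedules of the groups are independent of each other and of the coins.

A group's run is ***successful*** if some process accepts in it. A given process moves in all $T$ odd epochs with probability at least $F^{-2T^2}$. So some process does this with probability at least $1-e^{-2}$. Given the schedule, the first such process returns, and hence accepts, with probability at least $1-t/T\ge3/4$. Each run is therefore successful with probability at least $1/2$.

Call a register ***fragile*** in a run if it is written in some epoch and is not written in some later epoch.

**Lemma 8.** *For any fixed register $R$ and any fixed outcome of all coins, $R$ is fragile in a given group's run with probability at most $6T/\sqrt F$.*

*Proof.* Let $N_s$ be the number of processes that, at the start of epoch $s$, are eligible and have a write to $R$ as their next step. Let $\tau$ be the first epoch with $q_\tau N_\tau\ge1/\sqrt F$, or $\infty$ if there is none. Whether $s<\tau$ is determined at the start of epoch $s$. So $R$ is written before epoch $\tau$ with probability at most $2T/\sqrt F$.

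Now suppose $\tau$ is finite, condition on the history before epoch $\tau$, and fix an epoch $s>\tau$. Each of the $N_\tau$ processes independently makes its next move in epoch $s$ with probability
$$q_s\prod_{\tau\le i<s}(1-q_i)\ \ge\ q_s/2\ \ge\ Fq_\tau/2.$$
That move is a write to $R$. So $R$ goes unwritten in epoch $s$ with probability at most $e^{-\sqrt F/2}\le2/\sqrt F$.

Thus, except with probability $6T/\sqrt F$, the register is written in no epoch before $\tau$ and in every epoch after $\tau$. Such a register is not fragile. ∎

***Witnesses.*** In a successful run, take the accepting process with the smallest identifier. Its ***witness*** is the smallest set of steps that contains all of its steps and is closed under two rules:

- with any step, include the previous step of the same process;
- with any read, include the last earlier write to the same register, if there is one.

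A read with no earlier write to its register is ***initial***. In its original order, a witness is an execution in which every read returns what it did in the run. Hence the chosen process still accepts.

**Lemma 9.** *A witness has at most $w$ steps. It can be reordered so that every non-initial read of a non-fragile register follows the write it reads, with only other reads of that write in between. The reordering preserves all values read and the order of each process's steps.*

*Proof.* Consecutive steps of a process are at least two epochs apart. Let $a(s)$ be the largest size of the closure of a single step taken in epoch $s$ or earlier, with $a(s)=0$ for $s\le0$. The closure of such a write has at most $1+a(s-2)$ steps. The closure of such a read has at most $1+a(s-2)$ steps besides the closure of one write. Thus $a(s)\le2a(s-2)+2$, and $a(2T)<2^{T+1}=w$.

Consider a non-initial read of a non-fragile register, whose write is in epoch $s$. The register is written again in every later epoch, so the read is in epoch $s$ or $s+1$. Move each such read back to just after its write, and leave all other steps in place. No value read changes. Every step lands in its own epoch or the preceding one, so each process's steps keep their order. ∎

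From now on, witnesses are in this order. A ***block*** is a write together with the reads moved next to it, or any other single read. Each block accesses one register. Two witnesses are ***separated*** if neither writes a register that is fragile in the other's run.

**Lemma 10.** *Among any $w!+1$ pairwise separated witnesses from different groups, there are two that can be interleaved into an execution in which both chosen processes accept.*

*Proof.* For each register that a witness accesses, define its ***key block*** as follows. If the witness writes the register, this is the block of its first write. Otherwise, it is the block of its last read. The key blocks order the at most $w$ registers of the witness.

Take a uniformly random order on all registers accessed by the witnesses. It extends the order of any given witness with probability at least $1/w!$. By averaging, some order extends the orders of two witnesses, $W$ and $W'$.

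Go through the registers in this order. For a register $R$, advance each of $W$ and $W'$ that accesses $R$ to just before its key block for $R$. Then execute these key blocks, putting a read block before a write block. At the end, finish both witnesses. This interleaving keeps blocks intact and preserves the order of each witness.

We check that each read in $W$ returns its original value. The argument for $W'$ is symmetric.

- A register that is fragile in the run of $W$ is never written by $W'$.
- A non-initial read of a non-fragile register is in the same block as its write.
- An initial read of $R$ either precedes the key block of $W$ for $R$, or is itself that key block. In both cases, it is executed before any write to $R$ by $W'$.

The groups are disjoint, so no process can distinguish the interleaving from its own witness. ∎

*Proof (of Theorem 4).* Sample the coins once, and run each group alone from the initial configuration under its own random schedule. The expected number of unsuccessful runs is at most $\mu/2$. By Markov's inequality, more than $\mu/4=w!$ runs are successful with probability at least $1/3$.

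Fix an ordered pair of groups, and condition on the coins and on the schedule of the first group. Its witness, if it has one, writes at most $w$ registers. By Lemma 8, one of these is fragile in the second group's run with probability at most $6wT/\sqrt F$. So all witnesses are pairwise separated, except with probability at most $6\mu^2wT/\sqrt F=1/4$.

With positive probability, then, Lemma 10 applies. It gives an execution in which two processes with different inputs accept, contradicting safety. We conclude that
$$\min\{m,n\}<\mu g=2^{O(T^32^T)}.$$
Hence $t\ge(1/4-o(1))\log\log\min\{m,n\}$. ∎

Combining this with Theorem 2 and Corollary 1 settles both problems.

**Corollary 2.** *Against an oblivious adversary, the expected individual step complexity of $n$-process consensus from registers, on $n$ or more possible values, is $\Theta(\log\log n)$. That of $m$-valued adopt-commit is $\Theta(\log\log\min\{m,n\})$.*

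## 6 Future Work

Lemma 6 relies on the adversary not knowing which node of the progress tree a process has chosen. An adversary that sees past accesses could stall all processes working on one node, so it would be interesting to find a fast detector for that setting. The protocol of Theorem 3 needs unboundedly many registers, and we do not know how little space suffices for the same guarantee. We also have not tried to minimize total work. Can consensus on arbitrary values be solved with $O(\log\log n)$ expected steps per process and $O(n)$ expected steps in all?

## A Pseudo-code for the Rank-Pair Detector

Here `Split` runs a splitter and reports whether the caller won, and `Climb(name, x)` runs the tournament.

```
function Test(i, b)
    A[i, b] ← 1
    return (A[i, 1−b] is empty)

function Detect(x)
    for j ← 0 to h do
        z ← a uniformly random progress-tree node of height j
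        if j = 0 then
            if Test(z, x[z]) then P[z] ← x[z] else P[z] ← *
        else
            a ← P[left(z)];  b ← P[right(z)]
            if a and b are nonempty then P[z] ← concatenate(a, b)
            else read P[z]                            // dummy step
        r ← a uniformly random element of {1, ..., L^6}
        if Split(j, r) then return Climb((j, r), x)

    y ← P[root]
    if y is empty and the detector is patient then
        if Test(i, x[i]) passes for all i = 1, ..., L then y ← x
    if y = x then return Climb(0, x) else return reject
```
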